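\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\oo}{\mathsf{o}}
\newcommand{\gr}{\mathsf{g}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\wt}{wt}
\newcommand{\tile}[1]{\begin{tikzpicture}[baseline=9pt,scale=.9]\draw[gray](0,0) rectangle (1,1);#1\end{tikzpicture}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
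\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[On triple intersections of Schubert cells]{On triple intersections of Schubert cells in Lagrangian and orthogonal Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positive combinatorial rule for multiplying the torus-equivariant Segre--Schwartz--MacPherson classes of Schubert cells in Lagrangian and maximal orthogonal Grassmannians. The rule sums over tilings of a parallelogram with one reflecting side. We obtain (a) a cancellation-free formula for the Euler characteristic of the intersection of three Schubert cells in general position; (b) an equivariant refinement, for these varieties, of the sign theorem of Sch\"urmann, Simpson, and Wang; (c) a vertex model for the Segre classes of all Borel orbits of symmetric and skew-symmetric forms.

The identities come from the Yang--Baxter and reflection equations, and the positivity from a Temperley--Lieb resummation.
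\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Classical Schubert calculus counts the points common to three Schubert varieties in general position. When the intersection has positive dimension one can ask for an Euler characteristic instead, and these numbers are again structure constants of a ring. If $\s_\la$ is the torus-equivariant Segre--Schwartz--MacPherson (SSM) class of a Schubert cell $C_\la$ in a flag variety, then
\begin{equation}\label{eq:c}
\s_\la\,\s_\mu=\sum_\nu c_{\la\mu}^\nu(t)\,\s_\nu,\qquad\qquad c_{\la\mu}^\nu(0)=\chi\bigl(g_1C_\la\cap g_2C_\mu\cap C^\nu\bigr).
\end{equation}
Here $t$ stands for the equivariant parameters, $C^\nu$ is the opposite cell, and $g_1,g_2$ are general group elements.

Aluffi and Mihalcea \cite{AM} computed the Chern classes of Schubert cells by Demazure--Lusztig operators. With Sch\"urmann and Su \cite{AMSS} they identified these classes with the Maulik--Okounkov stable envelopes of the cotangent bundle. Su \cite{Su} gave a formula for $c_{\la\mu}^\nu$ in all Lie types, but it involves cancellations.

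Knutson and Zinn-Justin \cite{KZ2} found puzzle rules for \eqref{eq:c}, and for its $K$-theoretic version, on flag varieties of type A with few steps. Their rules are positive for up to three steps; see also the recent work of Gandhi \cite{Gan}. Sch\"urmann, Simpson, and Wang \cite{SSW} then used perverse sheaves to prove that, in every type, the Euler characteristic in \eqref{eq:c} is zero or has sign $(-1)^{\dim}$. Their proof does not say what the absolute value counts. To the best of our knowledge, no positive rule for these Euler characteristics has been found for Lagrangian or maximal orthogonal Grassmannians.

This paper supplies such a rule, equivariantly, for both families. Our results are as follows.

$\bullet$\quad We define \emph{puzzles} with boundary $(\la,\mu,\nu)$ and prove (Theorem \ref{th:main}) that
\begin{equation}\label{eq:main}
(-1)^{|\nu|-|\la|-|\mu|}\,c_{\la\mu}^\nu(t)=\sum_{\text{puzzles }\pi}2^{\kappa(\pi)}\wt(\pi).
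\end{equation}
Here $|\la|=\operatorname{codim}C_\la$, the integer $\kappa(\pi)$ counts certain curves in $\pi$, and $\wt(\pi)$ is a product of factors $\beta(\alpha)$ and $1+\beta(\alpha)$, where $\alpha$ is a positive root and $\beta(\alpha)=-\alpha/(1+\alpha)$.

$\bullet$\quad It follows that the left-hand side of \eqref{eq:main} is a polynomial in the $\beta(\alpha)$ with nonnegative integer coefficients. At $t=0$ we get a positive formula for the Euler characteristics (Corollary \ref{cr:euler}).

$\bullet$\quad We express the SSM class of every Borel orbit of symmetric or skew-symmetric forms through a partition function on a triangle (Theorem \ref{th:orbits}). In the symmetric case the boundary weights lie in a Clifford algebra. Classes of the rank loci were computed earlier by Promtapan and Rim\'anyi \cite{PR}.

Our method is the one that Borodin \cite{Bor} used for his symmetric rational functions. One defines a family of rational functions as partition functions of paths, controls permutations of the variables by the Yang--Baxter equation, and derives identities by cutting the lattice in two. We apply it to a lattice with a reflecting wall.

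Several further ingredients have precedents. The triangular domain is Kuperberg's \cite{Kup}, and the wall weights come from Olshanski's twisted Yangians \cite{Ol}. Reflection equations were applied to puzzles by Halacheva, Knutson, and Zinn-Justin \cite{HKZ}, who computed restrictions of Schubert classes to symplectic Grassmannians. Our triangle is related to the generic pipe dreams of \cite{KZg}, and to the bumpless pipe dreams for involutions of Hamaker--Weigandt \cite{HW} and Marberg--Morales--Yu \cite{MMY}. Reading a product off the last rows of a larger diagram is the mechanism of the separated descent rules \cite{Hu,FGX,KZ3}. The parity conditions in our orthogonal rule resemble the type D Temperley--Lieb calculus of Green \cite{Gr}. We do not treat the $K$-theoretic version of \eqref{eq:c}, or non-maximal isotropic Grassmannians.

Section \ref{sc:puzzles} states the rule. Section \ref{sc:weights} introduces the vertex model, and Section \ref{sc:orbits} identifies its partition functions with SSM classes. In Section \ref{sc:product} we obtain a signed formula for $c_{\la\mu}^\nu$, and in Section \ref{sc:positivity} we remove the signs. Section \ref{sc:degenerations} treats two degenerations.

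\section{Puzzles}\label{sc:puzzles}

We treat two cases in parallel, called C and D. The word \emph{form} means a symmetric bilinear form in case C and a skew-symmetric one in case D. We write $[n]=\{1,\dots,n\}$. For a subspace $K$ of a space with an ordered basis $e_1,e_2,\dots$, put $F_j=\langle e_1,\dots,e_j\rangle$ and
$$
\pos K=\{j: K\cap F_j\ne K\cap F_{j-1}\}.
$$

Let $E$ have basis $e_1,\dots,e_n$, and give $E^*$ the dual basis. Equip $E\oplus E^*$ with the pairing $((u,\phi),(u',\phi'))\mapsto\phi(u')\mp\phi'(u)$, with the minus sign in case C. Let $\G$ be the variety of $n$-dimensional isotropic subspaces. It is the Lagrangian Grassmannian in case C, and two copies of the maximal orthogonal Grassmannian in case D.

A torus $T$ acts on $e_i$ with weight $-t_i$. Its fixed points in $\G$ are the subspaces $E_S=\langle e_i,e_j^*: i\in S,\ j\notin S\rangle$, $S\subset[n]$. The positive roots are $t_i\pm t_j$ for $i<j$, together with $2t_i$ in case C. For $\la\subset[n]$, the Schubert cell and the opposite cell through $E_\la$ are
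$$
C_\la=\{\Lambda\in\G:\pos(\Lambda\cap E)=\la\},\qquad C^\la=\{\Lambda\in\G:\pos(\Lambda\cap E^*)=[n]\setminus\la\}.
$$
Put $\|\la\|=\sum_{i\in\la}(n-i)$. The codimension of $C_\la$ is $|\la|=\|\la\|+\#\la$ in case C, and $|\la|=\|\la\|$ in case D. Let $\s_\la$ and $\s^\la$ be the SSM classes of $C_\la$ and $C^\la$ (see Section \ref{sc:orbits}), and define $c_{\la\mu}^\nu\in\Q(t_1,\dots,t_n)$ by \eqref{eq:c}. Finally, set
$$
\rho(\alpha)=\frac1{1+\alpha},\qquad \beta(\alpha)=\rho(\alpha)-1=-\frac{\alpha}{1+\alpha}.
$$

\begin{definition}\label{df:board}
The \emph{board} consists of the unit squares $(i,j)$, in matrix coordinates, with $1\le i\le n$ and $i\le j\le n+i$. The square $(i,j)$ carries the parameter $\alpha=t_i-t_j$ if $j\le n$, and $\alpha=t_i+t_{j-n}$ if $j>n$. The squares $(i,n+i)$ are \emph{wall squares}, and their north and east edges form the \emph{wall}. The other $n^2$ squares are \emph{ordinary}.

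The \emph{$\la$-side} consists of the north edges of $(1,1),\dots,(1,n)$. The \emph{$\mu$-side} consists of the south edges of $(n,n+1),\dots,(n,2n)$. The \emph{$\nu$-side} consists of the south edges of $(1,1),\dots,(n,n)$.
\end{definition}

For $n=3$ the parameters are as follows, with the wall squares boxed:
$$
\begin{array}{cccccc}
0&t_1-t_2&t_1-t_3&\boxed{2t_1}\\
&0&t_2-t_3&t_1+t_2&\boxed{2t_2}\\
&&0&t_1+t_3&t_2+t_3&\boxed{2t_3}
\end{array}
$$

We fill the squares with pieces made of white, green, and blue arcs:
$$
\begin{array}{ccccc}
\tile{\draw[thick](0,.5)--(1,.5);\draw[thick,dashed](.5,0)--(.5,1);}&
\tile{\draw[thick](0,.5) arc(-90:0:.5);\draw[thick,dashed](.5,0) arc(180:90:.5);}&
\tile{\draw[thick](0,.5) arc(-90:0:.5);\draw[thick](.5,0) arc(180:90:.5);}&
\tile{\draw[thick,blue](0,.5) arc(90:0:.5);\draw[thick,blue](.5,1) arc(180:270:.5);}&
\tile{\draw[thick](0,.5) arc(90:0:.5);}\\[10pt]
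\text{crossing}&\text{mixed turn}&\text{pure turn}&\text{hook}&\text{cap}\\
1&1+\beta(\alpha)&\beta(\alpha)&1&1
\end{array}
$$
The last line gives the weight of the piece in a square with parameter $\alpha$. A crossing joins west to east and south to north, in two different colors. A turn joins west to north and south to east; its two arcs have different colors if it is mixed, and the same color if it is pure. A hook joins west to south and north to east, both in blue. A cap joins west to south.

\begin{definition}\label{df:puzzle}
A \emph{tiling} with boundary $(\la,\mu,\nu)$ is a filling of the board, with colors matching across edges, subject to the following rules.
\begin{enumerate}
\item An ordinary square contains a crossing, a turn, or a hook.
\item In case C a wall square contains a turn or a blue cap. In case D it contains a cap of any color.
\item The west edges of the squares $(i,i)$ are white. The $i$th edge of the $\la$-side is green if $i\in\la$, and white otherwise. The $i$th edge of the $\mu$-side is white if $i\in\mu$, and blue otherwise. The $i$th edge of the $\nu$-side is green if $i\in\nu$, and blue otherwise.
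\end{enumerate}
Its weight $\wt$ is the product of the weights of its pieces. The blue arcs join into disjoint curves. A tiling is a \emph{puzzle} if every blue curve with an end on the $\nu$-side has its other end on the $\mu$-side, and in addition:
\begin{itemize}
\item in case C, no blue curve has both ends on the $\mu$-side;
\item in case D, every blue curve with both ends on the $\mu$-side contains an odd number of caps, and every closed blue curve contains an even number of caps.
\end{itemize}
We let $\kappa(\pi)$ be the number of blue curves of $\pi$ that are closed or have both ends on the wall.
\end{definition}

\begin{theorem}\label{th:main}
Let $\la,\mu,\nu\subset[n]$. In case D assume that $\#\la\equiv\#\mu\equiv\#\nu\pmod2$. Then
$$
c_{\la\mu}^\nu=(-1)^{|\nu|-|\la|-|\mu|}\sum_\pi2^{\kappa(\pi)}\wt(\pi),
$$
where $\pi$ runs over the puzzles with boundary $(\la,\mu,\nu)$.
\end{theorem}

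\noindent\textbf{Comments.} \textbf{(i)} The parity assumption says that the three cells lie in the same component of $\G$. Otherwise $c_{\la\mu}^\nu=0$.

\noindent\textbf{(ii)} A square $(i,i)$ contains a crossing or a mixed turn, and has weight $1$. Every other parameter that occurs in a weight is a positive root.

\noindent\textbf{(iii)} The odd orthogonal Grassmannian $OG(n-1,2n-1)$ is isomorphic, with its Schubert cells, to one component of $\G$ in case D. Its constants are obtained by setting $t_n=0$.

\section{Vertex weights}\label{sc:weights}

Let $V=\C\oo\oplus U$ carry a symmetric bilinear pairing $\langle\,,\rangle$ with $\langle\oo,\oo\rangle=1$ and $\oo\perp U$. Let $\Cl(V)$ be the Clifford algebra, with $ab+ba=2\langle a,b\rangle$. Let $P$ be the flip of $V\otimes V$.

\begin{definition}\label{df:weights}
A square with parameter $\alpha$ acts from its (west, south) edges to its (north, east) edges by
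$$
X(\alpha)=P-\rho(\alpha):V\otimes V\to V\otimes V.
$$
A wall square with parameter $2x$ acts on its (west, south) edges by the map $K(x):V\otimes V\to\Cl(V)$,
$$
K(x)(a\otimes b)=\begin{cases}\langle a,b\rangle-\rho(2x)\,ab&\text{in case C},\\ \langle a,b\rangle&\text{in case D}.\end{cases}
$$
Consider the triangle of squares $(i,j)$, $1\le j\le i\le N$, with parameters $x_i+x_j$, in which the squares $(i,i)$ are wall squares. Place $\oo$ on each edge of its west boundary, and the letters of a word $w=w_1\otimes\dots\otimes w_N\in V^{\otimes N}$ on its south boundary. Apply all the operators, and multiply the outputs of the wall squares from top to bottom. We denote the result by $Z(w)=Z(w;x_1,\dots,x_N)$. It lies in the even part of $\Cl(V)$.
\end{definition}

Put $Y(\theta)=1-\theta P$, so that $X(\alpha)=-\rho(\alpha)Y(1+\alpha)$. We write $Y_i$ for $Y$ acting on the factors $i,i+1$.

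\begin{proposition}[Yang--Baxter and reflection equations]\label{pr:YB}
We have
\begin{equation}\label{eq:YB}
Y_2(u)Y_1(u+v)Y_2(v)=Y_1(v)Y_2(u+v)Y_1(u).
\end{equation}
With $\theta=x_1-x_2$ and $\eta=1+x_1+x_2$, we also have
\begin{equation}\label{eq:RE}
\bigl(K(x_1)\cdot K(x_2)\bigr)Y_2(\eta)Y_3(\theta)=\bigl(K(x_2)\cdot K(x_1)\bigr)Y_2(\eta)Y_1(\theta)
\end{equation}
as maps $V^{\otimes4}\to\Cl(V)$, where the dot is the product in $\Cl(V)$.
\end{proposition}

\begin{proof}
Equation \eqref{eq:YB} follows from $P^2=1$ and the braid relation. For \eqref{eq:RE}, write $a|b|c|d$ for $a\otimes b\otimes c\otimes d$. The products of the $Y$'s on the two sides send this tensor to
\begin{gather*}
a|b|c|d-\eta\,a|c|b|d-\theta\,a|b|d|c+\eta\theta\,a|d|b|c,\\
a|b|c|d-\eta\,a|c|b|d-\theta\,b|a|c|d+\eta\theta\,b|c|a|d.
\end{gather*}
The terms of \eqref{eq:RE} with no factor $\rho$ therefore agree, and this settles case D.

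In case C, multiply the difference of the two sides by $(1+2x_1)(1+2x_2)=(\eta+\theta)(\eta-\theta)$. Put $F=\langle c,d\rangle ab-\langle a,b\rangle cd$ and $G=\langle a,c\rangle bd-\langle b,d\rangle ac$. The terms with one factor $\rho$ add up to $2\theta(1+\eta)F+2\eta\theta G$. The terms with two such factors add up to
$$
-\theta(abdc-bacd)+\eta\theta(adbc-bcad)=-2\theta F-2\eta\theta(F+G).
$$
The total is zero.
\end{proof}

Let $\sigma_i$ be the transposition $(i,i+1)$, acting on words or on the variables $x$. Let $\partial_i=(1-\sigma_i)/(x_i-x_{i+1})$.

\begin{theorem}\label{th:exchange}
For $1\le i<N$ we have $Z(\sigma_iw)=(\sigma_i+\partial_i)Z(w)$.
\end{theorem}

\begin{proof}
Put $\theta=x_i-x_{i+1}$ and attach $Y_i(\theta)$ below columns $i,i+1$. By \eqref{eq:YB} it moves up through rows $N,\dots,i+2$, and exchanges the parameters of the two columns. By \eqref{eq:RE} it passes the squares $(i+1,i)$, $(i,i)$, $(i+1,i+1)$, exchanges the two wall parameters, and emerges on rows $i,i+1$. By \eqref{eq:YB} it then moves west and exchanges the parameters of these rows. Finally it multiplies $\oo\otimes\oo$ by $1-\theta$. Thus $Z(w)-\theta Z(\sigma_iw)=(1-\theta)\,\sigma_iZ(w)$, which is the claim.
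\end{proof}

\section{Segre classes of orbits of forms}\label{sc:orbits}

Let a torus act on a smooth quasi-projective variety $M$. An invariant constructible function $f$ has an equivariant Chern--Schwartz--MacPherson class $c_*(f)$, and an SSM class $\s(f)=c_*(f)/c(TM)$. For a subset $\Omega$ we write $\s(\Omega)=\s(\mathbf 1_\Omega)$. We use three known facts.

\begin{enumerate}
\item[(F1)] The map $c_*$ is linear, and $c_*(1)=c(TM)$. It commutes with proper equivariant push-forward, where functions are integrated over the fibers against the Euler characteristic. It is compatible with external products and with homomorphisms of tori \cite{Oh1}.
\item[(F2)] Let $\Phi$ be an equivariant map of smooth varieties that is transverse to all strata of an invariant Whitney stratification of the target. If $f$ is constant on the strata, then $\s(f\circ\Phi)=\Phi^*\s(f)$ \cite{Oh2,Sch}. This applies to every submersion.
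\item[(F3)] We have $\int_\G\s_\la\,\s^\nu\,c(T\G)=\delta_{\la\nu}$ \cite{AMSS}.
\end{enumerate}
By (F1), in a line of weight $\alpha$ the origin has class $1-\rho(\alpha)$ and its complement has class $\rho(\alpha)$. By (F3),
\begin{equation}\label{eq:dual}
\s_\mu\,\s^\nu=\sum_\la c_{\la\mu}^\nu\,\s^\la,
\end{equation}
since both \eqref{eq:c} and \eqref{eq:dual} have the coefficients $\int_\G\s_\la\s_\mu\s^\nu c(T\G)$.

Let $\mathcal M_N$ be the space of forms on $\C^N$. The diagonal torus acts on $e_i$ with weight $-x_i$, so the entry $A_{ij}$ has weight $x_i+x_j$. The upper triangular group has finitely many orbits $O_z$ on $\mathcal M_N$ \cite{BC,Ch}. They are indexed by the involutions $z$ of subsets of $[N]$, without fixed points in case D. The orbit $O_z$ contains the form $A_z$ whose only nonzero entries with $i\le j$ are $A_{i,z(i)}=1$.

We call the two-cycles of $z$ \emph{arcs}, and the points outside its domain \emph{holes}. Let $A_{[m]}$ be the restriction of $A$ to $F_m$. For $A\in O_z$ we have
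\begin{equation}\label{eq:kernel}
\pos\ker A_{[m]}=\{i\le m: i\text{ is a hole or }z(i)>m\},
\end{equation}
because the left-hand side is constant on the orbit.

Let $f$ be a function on orbits. Define $H_if(A)$ as the integral over $c\in\C$, against the Euler characteristic, of the value of $f$ on $A$ written in the basis where $e_i,e_{i+1}$ are replaced by $e_{i+1}+ce_i,\ e_i$.

\begin{lemma}\label{lm:hecke}
\textbf{(i)} $\s(H_if)=(\sigma_i+\partial_i)\,\s(f)$.

\textbf{(ii)} $H_if(z)=f(\sigma_iz\sigma_i)$, unless both $i$ and $i+1$ are fixed points of $z$. In that case $H_if(z)=2f(z')-f(z)$, where $z'$ is obtained by joining these two points by an arc.
\end{lemma}

\begin{proof}
(i) The flags that agree with $F_\bullet$ except possibly in step $i$ form a line $\mathbb P^1$, with tangent weight $\theta=x_i-x_{i+1}$ at $F_\bullet$. Evaluating $f$ in a basis adapted to such a flag gives a function on $\mathbb P^1\times\mathcal M_N$ whose push-forward is $f+H_if$. By (F2), its SSM class restricts to $\s(f)$ and $\sigma_i\s(f)$ over the two fixed points of $\mathbb P^1$. Since $c(T\mathcal M_N)$ is symmetric in $x$, localization gives
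$$
\s(f+H_if)=\frac{1+\theta}{\theta}\,\s(f)-\frac{1-\theta}{\theta}\,\sigma_i\s(f).
$$

(ii) Take $A=A_z$. The value $c=0$ contributes $f(\sigma_iz\sigma_i)$. Unless both points are fixed, the character $x_i-x_{i+1}$ is nontrivial on the connected stabilizer of $A_z$ in the torus. The integrand is then constant on $\C^*$, which contributes $0$. If both points are fixed, the new form has the block $\left[\begin{smallmatrix}1+c^2&c\\c&1\end{smallmatrix}\right]$. It lies in $O_{z'}$ for two values of $c$, and in $O_z$ on a set of Euler characteristic $-1$.
\end{proof}

For $a,b\in U$ put $(a,b)=-\langle a,b\rangle$ and $\gamma_a=a\oo\in\Cl(V)$. Then
\begin{equation}\label{eq:gamma}
\gamma_a\gamma_b+\gamma_b\gamma_a=2(a,b).
\end{equation}
From now on, each letter of a word $w$ is $\oo$ or lies in $U$. If the holes of $z$ are exactly the positions of $\oo$ in $w$, set
$$
f_w(z)=\prod_{\text{arcs }\{i,j\}}(w_i,w_j)\prod_{\text{fixed points }i}\gamma_{w_i},
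$$
with the last product in increasing order of $i$. Otherwise set $f_w(z)=0$.

\begin{theorem}\label{th:orbits}
We have $Z(w)=\sum_zf_w(z)\,\s(O_z)$.
\end{theorem}

\begin{proof}
Expand every $X$ and every $K$ into its terms. In each resulting term, every letter occurs once, either in a pairing or as a Clifford factor. Use the Clifford relations to move the $\oo$'s to the front and to put the other letters in increasing order of position. This gives $Z(w)=\sum_zf_w(z)Z_z$, with rational functions $Z_z(x)$ that do not depend on $U$ or on the letters. We must show that $Z_z=\s(O_z)$.

Lemma \ref{lm:hecke}(ii) and \eqref{eq:gamma} give $H_if_w=f_{\sigma_iw}$. Suppose that the letters in $U$ form a basis with an indeterminate Gram matrix. Then the nonzero elements $f_w(z)$ are linearly independent. Hence Theorem \ref{th:exchange} shows that the map $f\mapsto\sum_zf(z)Z_z$ intertwines $H_i$ with $\sigma_i+\partial_i$. By Lemma \ref{lm:hecke}(i), so does $\s$. The space $\mathcal K$ of functions on which these two maps agree is thus stable under all $H_i$. We prove by induction on $N$ that it contains every indicator $\mathbf 1_z$. The case $N=0$ is trivial.

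Suppose that $1$ is a hole of $z$. Then $w_1=\oo$, and every edge adjacent to the first column carries $\oo$. Removing this column divides $Z_z$ by $\prod_j(1-\rho(x_1+x_j))$, where $j\ge1$ in case C and $j\ge2$ in case D. The same factor is the class of the condition that the first row of $A$ vanishes. So $\mathbf 1_z\in\mathcal K$.

Suppose that $z(1)=N>1$. Let $z^-$ be obtained by deleting $N$, so that $1$ becomes a hole. The letter $w_N$ enters the last wall square directly, and the reordering never moves it past another letter of $U$. Hence $\langle w_1,w_N\rangle$ arises only when $w_1$ turns east in the square $(N,1)$ and goes straight to that wall square. The last row then contributes $\rho(x_1+x_N)(w_1,w_N)$ and passes the word $\oo w_2\cdots w_{N-1}$ upward. So $Z_z=\rho(x_1+x_N)Z_{z^-}$. On the other hand,
$$
O_z=\{A:A_{[N-1]}\in O_{z^-},\ A_{1N}\ne0\},
$$
because adding multiples of $e_1$ to the other basis vectors clears the rest of the last column. So $\mathbf 1_z\in\mathcal K$ again.

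By Lemma \ref{lm:hecke}(ii), $H_i\mathbf 1_z=\mathbf 1_{\sigma_iz\sigma_i}$ whenever $i$ or $i+1$ is a hole, or an end of an arc other than $\{i,i+1\}$. Such moves are reversible. They bring any hole to position $1$, and any arc to $\{1,N\}$. Only the identity $z=\mathrm{id}$ in case C remains. For $N=1$ we have $Z(w_1)=\rho(2x_1)\gamma_{w_1}$, as required. For $N\ge2$, use $H_1\mathbf 1_y=\mathbf 1_y+2\cdot\mathbf 1_{\mathrm{id}}$ with $y=\sigma_1$.
\end{proof}

We now fix $U$. It has a basis $\gr,\LL,\RR$, and the nonzero pairings are
$$
(\gr,\gr)=(\LL,\RR)=(\RR,\LL)=(\RR,\RR)=1.
$$
The even part of $\Cl(V)$ has the basis $\gamma_\LL^a\gamma_\gr^b\gamma_\RR^c$ with $a,b,c\in\{0,1\}$. Let $\tau$ be the linear functional equal to $1$ on the basis elements with $a=0$, and to $0$ on the others. For every even element $\xi$,
\begin{equation}\label{eq:tau}
\tau(\gamma_\LL\xi)=0,\qquad\tau(\gamma_\gr\xi)=\tau(\xi).
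\end{equation}

\begin{corollary}\label{cr:words}
Let $\xi$ be an even element of $\Cl(V)$.

\textbf{(i)} If $w$ is a word in $\oo,\gr$, then $\tau(Z(w)\xi)=\tau(\xi)\,\s\{A:\pos\ker A=\{i:w_i=\oo\}\}$.

\textbf{(ii)} If $w$ is a word in $\oo,\gr,\LL$ that contains $\LL$, then $\tau(Z(w)\xi)=0$.

\textbf{(iii)} If the first $m$ letters of $w$ lie in $\{\gr,\LL\}$ and the others lie in $\{\oo,\RR\}$, then
$$
\tau Z(w)=\s\bigl\{A:\ \pos\ker A_{[m]}=\{i:w_i=\LL\},\ \ \pos\ker A=\{i:w_i=\oo\}\bigr\}.
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:orbits} with \eqref{eq:kernel} and \eqref{eq:tau}. Part (i) is immediate. In (ii), $f_w(z)$ vanishes unless every $\LL$ sits at a fixed point, and then $\gamma_\LL$ can be moved to the front. In (iii), a fixed $\LL$ gives zero for the same reason. Hence $\tau f_w(z)=1$ when the holes are the $\oo$'s, each $\LL$ is joined to an $\RR$, and each $\gr$ is fixed or joined to a $\gr$. In all other cases $\tau f_w(z)=0$. These are the stated conditions on the two kernels.
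\end{proof}

\section{A product identity}\label{sc:product}

For subsets of $[n]$ we use three words of length $n$:
\begin{itemize}
\item $u_\la$ has $\gr$ at the positions in $\la$, and $\oo$ elsewhere;
\item $v_\mu$ has $\oo$ at the positions in $\mu$, and $\RR$ elsewhere;
\item $w_\nu$ has $\gr$ at the positions in $\nu$, and $\LL$ elsewhere.
\end{itemize}
Fix $S\subset[n]$, and put $m=\#S$ and $t_S=(t_i)_{i\in S}$. We write $|_S$ for restriction to the fixed point $E_S$.

\begin{proposition}\label{pr:local}
\textbf{(i)} Let $w$ be a word of length $m+n$ in $\oo,\gr$, and let $\xi$ be even. Then $\tau(Z(w;t_S,-t)\,\xi)$ equals $\s^\la|_S\,\tau(\xi)$ if $w=\gr^mu_\la$. It vanishes if one of the first $m$ letters is $\oo$.

\textbf{(ii)} We have $\tau Z(\gr^mw_\nu v_\mu;\,t_S,-t,t)=\s^\nu|_S\ \s_\mu|_S$.
\end{proposition}

\begin{proof}
We begin with a general construction. Let $W=W'\oplus W''$, where $W''$ is spanned by the last $n$ basis vectors. For a form $A$ on $W$ with $\ker A\cap W'=0$, put
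$$
\Lambda(A)=\bigl\{\bigl(v'',\,A(v,\cdot)|_{W''}\bigr):v\in W,\ A(v,W')=0\bigr\}\subset W''\oplus W''^*,
$$
where $v''$ is the component of $v$ in $W''$. This is an $n$-dimensional isotropic subspace, identified with $W'^\perp=\{v:A(v,W')=0\}$. Its intersection with $W''$ is the projection of $\ker A$, so
\begin{equation}\label{eq:shift}
\pos\ker A=\dim W'+\pos(\Lambda(A)\cap W'').
\end{equation}
The tangent space at $\Lambda(A)$ to the isotropic Grassmannian is the space of forms on $\Lambda(A)$. The differential of $\Lambda$ sends a variation of $A$ to its restriction to $W'^\perp$. Hence $\Lambda$ is a submersion.

Now take $W_1=\langle e_i:i\in S\rangle$, $W_2=E^*$, and $W_3=E$, and form their external direct sum in this order. The action of $T$ corresponds to $x=(t_S,-t,t)$. Let $\mathcal U$ be the open set of forms $A$ with
$$
\ker A_{[m+n]}\cap W_1=0,\qquad\ker A\cap(W_1\oplus W_2)=0.
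$$
The construction gives two equivariant submersions $\mathcal U\to\G$. They are $\Lambda_1(A)=\Lambda(A_{[m+n]})$, with $W''=W_2$, and $\Lambda_2(A)=\Lambda(A)$, with $W''=W_3$.

Let $A_0$ be the form that pairs $e_i\in W_1$ with $e_i^*\in W_2$ for $i\in S$, pairs $e_j^*\in W_2$ with $e_j\in W_3$ for $j\notin S$, and has no other nonzero entries. It is a $T$-fixed point of $\mathcal U$, and $\Lambda_1(A_0)=\Lambda_2(A_0)=E_S$. Since a space of forms is a vector space, a $T$-equivariant class on it equals its restriction to any $T$-fixed point.

For (i), restrict the class in Corollary \ref{cr:words}(i) to $(A_0)_{[m+n]}$. By \eqref{eq:shift}, near this point the set in question is $\Lambda^{-1}(C^\la)$ in the first case, and is empty in the second. Apply (F2).

For (ii), the set in Corollary \ref{cr:words}(iii) meets $\mathcal U$ in the preimage of $C^\nu\times C_\mu$ under $(\Lambda_1,\Lambda_2)$. The products of cells are the orbits of an algebraic group, so they form a Whitney stratification of $\G\times\G$. By (F1) and (F2), it suffices to show that $(\Lambda_1,\Lambda_2)$ is transverse to each of them.

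As $\Lambda_2$ is a submersion, this holds if $\Lambda_1$ remains a submersion on $\Lambda_2^{-1}(C_\mu)$. Near any of its points $A$, that set contains all forms with the same kernel $K=\ker A$. These fill an open subset of the space of forms on $W/K$. Since $W_1\oplus W_2$ embeds in $W/K$, restricting them to $W_1\oplus W_2$ is a submersion. Composing with $\Lambda$ gives the claim.
\end{proof}

Next we put the operators of Definition \ref{df:weights} on the board of Definition \ref{df:board}. Place $\oo$ on the west edges of the squares $(i,i)$, place $w_\nu$ on the $\nu$-side, and place $v_\mu$ on the $\mu$-side. Take the coefficient of $u_\la$ on the $\la$-side, multiply the outputs of the wall squares from top to bottom, and apply $\tau$. Denote the result by $M_{\la\mu}^\nu$.

\begin{theorem}\label{th:signed}
We have $c_{\la\mu}^\nu=M_{\la\mu}^\nu$.
\end{theorem}

\begin{proof}
Cut off the last $n$ rows of the triangle in Proposition \ref{pr:local}(ii), and expand in the basis $\oo,\gr,\LL,\RR$ along the cut. This gives the branching relation
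$$
Z(\gr^mw_\nu v_\mu;\,t_S,-t,t)=\sum_wZ(w;\,t_S,-t)\,\xi_w,
$$
where $w$ runs over words of length $m+n$ and $\xi_w$ is the contribution of the last $n$ rows. Letters move only north and east, so no $w$ contains $\RR$. Apply $\tau$. By Corollary \ref{cr:words}(ii) and Proposition \ref{pr:local},
\begin{equation}\label{eq:branch}
\s^\nu|_S\ \s_\mu|_S=\sum_\la\s^\la|_S\ \tau(\xi_{\gr^mu_\la}).
\end{equation}

We claim that $\tau(\xi_{\gr^mu_\la})=M_{\la\mu}^\nu$. Number the last $n$ rows $1,\dots,n$. Consider a run of squares in one column whose west edges all carry $\oo$. If a south edge in the run carries $\oo$, then so do all the north edges above it in the run. If instead none of the north and south edges carries $\oo$, then all letters go straight, with weight $1$, and the east edges carry $\oo$.

Each of the first $m$ columns has $\gr$ at the top. Proceeding from the left, we see that these columns are frozen with weight $1$. Column $m+i$ meets row $i$ in a square with parameter $0$, and $X(0)(\oo\otimes\oo)=0$. By induction on $i$, its west edges in rows $i,\dots,n$ carry $\oo$, and its squares below row $i$ are frozen as well. What remains is exactly the board with the stated boundary letters. This proves the claim.

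Thus \eqref{eq:branch} says that $\s^\nu\s_\mu=\sum_\la M_{\la\mu}^\nu\s^\la$ at every fixed point. Now compare with \eqref{eq:dual}.
\end{proof}

\section{Positivity}\label{sc:positivity}

In the basis $\oo,\gr,\LL,\RR$, the terms of $M_{\la\mu}^\nu$ have both signs. We remove the cancellations by keeping the plane $Q=\langle\LL,\RR\rangle$ undivided. Call $\oo$ white, $\gr$ green, and the vectors of $Q$ blue. Throughout this section
$$
\ell=\#\la,\qquad p=\#\mu,\qquad k=\#\nu,\qquad r=n-k.
$$

We first expand the operators into pieces. The operator $-X(\alpha)=1+\beta-P$ acts as follows:
\begin{itemize}
\item on two different colors, as a mixed turn of weight $1+\beta$ minus a crossing;
\item on $\oo\otimes\oo$ and $\gr\otimes\gr$, as a pure turn of weight $\beta$;
\item on $Q\otimes Q$, as a pure turn of weight $\beta$ plus $1-P$, which we draw as a hook.
\end{itemize}
In case C we have $-K(a\otimes b)=\beta\,ab+\frac12(ab-ba)$. This is $(1+\beta)ab$ for different colors, and $\beta\,ab$ for two white or two green letters. For two blue letters we draw the first summand as a pure turn and the second as a cap. In case D we have $K(a\otimes b)=\frac12(ab+ba)$. This vanishes for different colors, and we draw it as a cap.

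So $M_{\la\mu}^\nu$ is a sum over tilings $\pi$. Crossings and turns do not change the order of the blue letters. Define the \emph{blue factor} $\mathcal B(\pi)$ in three steps. Start with $\LL^{\otimes r}\otimes\RR^{\otimes(n-p)}$ and apply $1-P$ for each hook. Then, for each blue cap, apply $\frac12(1-P)$ in case C and $\frac12(1+P)$ in case D. Finally apply $a_1\otimes a_2\otimes\cdots\mapsto\tau(\gamma_{a_1}\gamma_{a_2}\cdots)$.

\begin{lemma}\label{lm:sign}
Put $\epsilon=\binom r2+r$ in case C, and $\epsilon=\binom r2$ in case D. Under the assumptions of Theorem \ref{th:main},
$$
M_{\la\mu}^\nu=(-1)^{|\la|+|\mu|+|\nu|+\epsilon}\sum_{\text{tilings }\pi}\wt(\pi)\,\mathcal B(\pi).
$$
\end{lemma}

\begin{proof}
Passing to $-X$, and in case C to $-K$, produces the sign $(-1)^{n^2+n}=1$ in case C and $(-1)^n$ in case D. It remains to collect the signs of the crossings and of the Clifford product.

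Order the colors as white $<$ green $<$ blue, and let $\inv$ count the inversions of a sequence of colors. The input sequence is read along the west and south edges of $(1,1),\dots,(n,n)$, and then along the $\mu$-side. The output sequence is read along the $\la$-side, and then along the west and south edges of the wall squares. A crossing exchanges two neighboring distinct colors, and the other pieces preserve the sequence. So the number of crossings is congruent to $\inv(\mathrm{in})+\inv(\mathrm{out})$ modulo $2$.

For a set $S$, the number of pairs $i<j$ with $i\in S$ and $j\notin S$ is $\|S\|-\binom{\#S}2$. The wall squares receive $\ell+p$ white letters and $k-\ell$ green ones. Hence, modulo $2$,
\begin{align*}
\inv(\mathrm{in})&\equiv\tbinom n2+np+\Bigl(kr+\|\nu\|+\tbinom k2\Bigr)+\Bigl(p(n-p)+\|\mu\|+\tbinom p2\Bigr),\\
\inv(\mathrm{out})&\equiv\|\la\|+\tbinom\ell2+\ell(\ell+p)+\inv(\mathrm{wall}).
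\end{align*}

Letters of different colors anticommute in $\Cl(V)$. Sorting the Clifford product by color therefore cancels $\inv(\mathrm{wall})$. It leaves $\oo^{\ell+p}a_1\cdots a_f$, where $f=2n-\ell-p$ and the green letters precede the blue ones. We have
$$
\oo^{\ell+p}a_1\cdots a_f=(-1)^{f(f+1)/2}\gamma_{a_1}\cdots\gamma_{a_f},\qquad\tfrac{f(f+1)}2\equiv n+\tbinom{\ell+p}2.
$$
By \eqref{eq:tau} the factors $\gamma_\gr$ may be dropped, which leaves $\mathcal B(\pi)$.

Now use $\binom n2=\binom k2+kr+\binom r2$ and $\binom{\ell+p}2=\binom\ell2+\ell p+\binom p2$. The exponents from the crossings and the Clifford product add up to
$$
\|\la\|+\|\mu\|+\|\nu\|+\tbinom r2+n+\ell+p\pmod 2.
$$
In case C this is $|\la|+|\mu|+|\nu|+\binom r2+r$. In case D the initial sign cancels $n$, and $\ell+p$ is even.
\end{proof}

\begin{lemma}\label{lm:blue}
We have $\mathcal B(\pi)=(-1)^\epsilon\,2^{\kappa(\pi)}$ if $\pi$ is a puzzle, and $\mathcal B(\pi)=0$ otherwise.
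\end{lemma}

\begin{proof}
Let $\omega$ be the skew pairing on $Q$ with $\omega(\LL,\RR)=1$. Then
$$
(1-P)(a\otimes b)=\omega(a,b)\,(\LL\otimes\RR-\RR\otimes\LL).
$$
Number the blue tensor factors $1,2,\dots$, and identify the even-numbered ones with $Q^*$ by $b\mapsto\omega(\cdot,b)$. On any two neighboring factors, $1-P$ then becomes evaluation followed by insertion of the identity of $Q$, with no sign. Therefore $\mathcal B(\pi)$ is the product, over the blue curves, of the contractions along them.

The inputs numbered $1,\dots,r$ carry $\LL$ and lie on the $\nu$-side. The others carry $\RR$ and lie on the $\mu$-side. A curve between two inputs joins an odd one to an even one; we call their letters $a_{\rm odd}$ and $a_{\rm even}$. No curve enclosed between such a curve and the input boundary can reach a wall square.

\smallskip\noindent\emph{Case C.} From $\tau(\gamma_\LL\xi)=0$, $\gamma_\RR^2=1$, and $\tau(\gamma_\RR\gamma_\LL\xi)=2\tau(\xi)$ we get $\tau(\gamma_{a_1}\gamma_{a_2}\cdots)=\prod_j\phi_j(a_j)$. Here the linear functional $\phi_j$ depends only on the parity of $j$:
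$$
\phi_{\rm odd}(\LL)=0,\quad\phi_{\rm odd}(\RR)=1,\qquad\phi_{\rm even}(\LL)=2,\quad\phi_{\rm even}(\RR)=1.
$$
We have $(\phi_{\rm odd}\otimes\phi_{\rm even})(\LL\otimes\RR-\RR\otimes\LL)=-2$. Hence a cap, in either position, acts as minus the evaluation. Apart from this factor $-1$ for each cap, the curves have the following values:
\begin{itemize}
\item a curve between two inputs has value $\omega(a_{\rm odd},a_{\rm even})$;
\item a curve from the $j$th input $a$ to the wall has value $\phi_j(a)$;
\item a curve from the wall to the wall has value $-2$;
\item a closed curve has value $2$.
\end{itemize}

A curve joining two $\LL$'s or two $\RR$'s gives zero, so suppose there is none. If some $\LL$ is joined to the wall, then by planarity so is the first one, and $\phi_1(\LL)=0$. Thus $\mathcal B(\pi)=0$ unless $\pi$ is a puzzle.

In a puzzle, input $j\le r$ is joined to input $2r+1-j$. These curves contribute $(-1)^{\lfloor r/2\rfloor}=(-1)^{\binom r2}$. The remaining $\RR$'s are joined to the wall and contribute $1$. Counting the blue letters that enter the wall squares, we find that the number of caps plus the number of wall-to-wall curves equals $r$. This gives $\mathcal B(\pi)=(-1)^{\binom r2+r}2^{\kappa(\pi)}$.

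\smallskip\noindent\emph{Case D.} Every blue cap occupies an odd position and the next one. It acts by
$$
a\otimes b\mapsto(a,b)=\omega(Ja,b),\qquad\text{where}\quad J\LL=\LL,\quad J\RR=\LL-\RR.
$$
Note that $J^2=1$ and $\operatorname{tr}J=0$. A closed curve with $h$ caps has value $\operatorname{tr}J^h$, which is $2$ for even $h$ and $0$ for odd $h$.

A curve between two inputs with $h$ caps has value $\omega(J^ha_{\rm odd},a_{\rm even})$. For two $\LL$'s this is $0$. For two $\RR$'s it is $1$ if $h$ is odd, and $0$ if $h$ is even. Thus $\mathcal B(\pi)=0$ unless $\pi$ is a puzzle.

In a puzzle, each curve joining two $\RR$'s contains a cap, so no other curve between inputs encloses it. Hence input $j\le r$ is again joined to input $2r+1-j$. For odd $j$ this curve has value $\omega(J^h\LL,\RR)=1$. For even $j$ it is enclosed by the curve from input $1$, so $h=0$ and its value is $\omega(\RR,\LL)=-1$. This gives $\mathcal B(\pi)=(-1)^{\binom r2}2^{\kappa(\pi)}$.
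\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Combine Theorem \ref{th:signed} with Lemmas \ref{lm:sign} and \ref{lm:blue}.
\end{proof}

\section{Degenerations}\label{sc:degenerations}

\subsection{Euler characteristics: $t=0$}
The formula $c_{\la\mu}^\nu=\int_\G\s_\la\,\s_\mu\,c_*(\mathbf 1_{C^\nu})$, Kleiman's transversality theorem, and (F2) give the second identity in \eqref{eq:c}; see \cite{Sch,SSW}. At $t=0$ a pure turn has weight $0$, and every other piece has weight $1$.

\begin{corollary}\label{cr:euler}
Under the assumptions of Theorem \ref{th:main}, for general $g_1,g_2$ in $Sp_{2n}$ (case C) or $SO_{2n}$ (case D),
$$
(-1)^{|\nu|-|\la|-|\mu|}\,\chi\bigl(g_1C_\la\cap g_2C_\mu\cap C^\nu\bigr)=\sum_\pi2^{\kappa(\pi)},
$$
where $\pi$ runs over the puzzles with boundary $(\la,\mu,\nu)$ that have no pure turns.
\end{corollary}

For example, take case C with $n=2$, so that $\G$ is a three-dimensional quadric, and let $\la=\mu=\{2\}$.

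For $\nu=\{1,2\}$ the intersection is a conic with four points removed, and $\chi=-2$. There are two puzzles without pure turns. Both have mixed turns in $(1,1)$, $(1,2)$, $(2,2)$ and in the wall squares. The square $(2,3)$ contains a crossing in one puzzle and a mixed turn in the other.

For $\nu=\{1\}$ the intersection consists of two points. There is one puzzle without pure turns. It has a hook in $(2,3)$, and the upper arc of this hook runs from the wall to the wall, so $\kappa=1$.

\subsection{The lowest degree}
As a power series, $\s_\la$ begins with the equivariant class of $\overline{C_\la}$. Hence $c_{\la\mu}^\nu$ has no terms of degree below $d=|\la|+|\mu|-|\nu|$. Its term of degree $d$ is the structure constant of the Schubert basis of $H_T^*(\G)$; the problem of computing these constants positively is discussed in \cite{RYY}.

A puzzle with $j$ pure turns has lowest term $(-1)^j2^{\kappa(\pi)}\prod\alpha$, where the product is over the parameters of its pure turns. Such terms cannot cancel, so every puzzle has $j\ge d$. The term of degree $d$ is therefore $\sum2^{\kappa(\pi)}\prod\alpha$, summed over the puzzles with exactly $d$ pure turns.

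\end{document}
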